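# Cyclotomic torsion of modular Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Ogg's torsion conjecture over the maximal abelian extension of $\mathbb Q$. For every $N$, the torsion subgroups of $J(N)(\mathbb Q^{\rm ab})$ and $J_1(N)(\mathbb Q^{\rm ab})$ equal the cuspidal subgroups up to a group killed by $32$. For odd $N>1$ with $s$ distinct prime factors, the quotient is exactly $(\mathbb Z/2)^{2^{s-1}-s}$. The main step is a Kronecker–Weber theorem for the field of all modular functions.

## 1. Introduction

For a congruence subgroup $\Gamma$, let $X_\Gamma$ be the modular curve over $\mathbb Q^{\rm ab}$, $Y_\Gamma$ the complement of its cusps, and $J_\Gamma$ its Jacobian. Let $C_\Gamma$ be the subgroup of $J_\Gamma$ generated by differences of cusps. By the Manin–Drinfeld theorem,
$$C_\Gamma\subset J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}.$$
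Ogg's conjecture and its generalizations ask how much of the torsion the cusps explain.

### Previous results

Over $\mathbb Q$, Mazur [Ma] proved that the torsion of $J_0(N)$ is cuspidal for prime $N$. Ohta [O1, O2] and Yoo [Y] treated $J_1$ at prime level and $J_0$ at composite level, away from certain primes. Yoo and Yu [YY] determined the rational cuspidal subgroup of $J_0(N)$ when the largest square dividing $N$ is odd and has at most two prime factors.

The best result is in the recent preprint [RT]. It proves the generalized Ogg conjecture and Yoo's conjecture for all $N$; it reports that Laurent has also announced a proof. More generally, it determines the $\mathbb Q$-rational torsion, modulo rational cuspidal divisors, for all curves between $X_1(N)$ and $X_0(N)$. I have not seen the proofs in [RT], and nothing below depends on it.

The cusps are defined over cyclotomic fields, so results over $\mathbb Q$ in general see only part of $C_\Gamma$. Over cyclotomic fields much less is known. Ribet [Ri] proved that $J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}$ is finite. Vatsal [V] studied the $\mu$-type subgroups of $J_0(N)$. For odd $N$ and away from $6N$, Ren [Re] compared the Hecke supports of the cuspidal group of $J_0(N)$ and of the torsion over its field of definition. Whether all torsion over the field of the cusps is cuspidal is asked, for example, in [Lu].

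### New results

Let $\mathbb Q^{\rm cm}$ be the compositum of all CM fields. It contains $\mathbb Q^{\rm ab}$ and every totally real field.

**Theorem A.** *Let $N\ge1$ and let $\Gamma$ be $\Gamma(N)$ or $\Gamma_1(N)$. Then*
$$32\cdot J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}\subset C_\Gamma .$$
*Moreover, every point of odd order in $J_\Gamma(\mathbb Q^{\rm cm})$ lies in $C_\Gamma$.*

**Theorem B.** *Suppose in addition that $N>1$ is odd and has $s$ distinct prime factors. Then*
$$J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}/C_\Gamma\cong(\mathbb Z/2)^{\,2^{s-1}-s}.$$
*In particular, all cyclotomic torsion is cuspidal if and only if $s\le2$.*

Thus $J_1(p)(\mathbb Q^{\rm ab})_{\rm tors}$ and $J(p)(\mathbb Q^{\rm ab})_{\rm tors}$ are exactly the cuspidal groups for every prime $p$. The first odd level with non-cuspidal cyclotomic torsion is $105$.

Theorem A applies to any congruence subgroup $\Gamma'\supset\Gamma$, such as $\Gamma_0(N)$ or a Cartan subgroup. A point of odd order in $J_{\Gamma'}(\mathbb Q^{\rm cm})$ becomes cuspidal in $J_\Gamma$. By push-forward, it is itself cuspidal if its order is prime to $[\Gamma':\Gamma]$. The Shimura subgroup of $J_0(11)$ shows that some such condition is needed.

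Both theorems come from a result at infinite level. Let $\mathcal F$ be the field of modular functions of all levels with cyclotomic Fourier coefficients. Let $\mathcal R\subset\mathcal F$ be the ring of those holomorphic on the upper half-plane $\mathfrak H$. Write $\mathbb A$ for the finite adeles.

**Theorem C.** *The torsion subgroup of $\operatorname{Pic}\mathcal R$ is killed by $4$. For odd $N\geq 3$, the image of $(\operatorname{Pic}Y_{\Gamma(N)})_{\rm tors}$ in $\operatorname{Pic}\mathcal R$ is fixed by $SL_2(\mathbb A)$.*

By Kummer theory and Proposition 5.2, this gives a Kronecker–Weber theorem: *every abelian extension of $\mathcal F$ of odd degree that is unramified outside the cusps lies in a field generated by roots of constants and roots of Siegel units.*

I do not determine the exact $2$-primary quotient for even $N$, and $32$ is not claimed to be optimal. The formula of Theorem B fails for even $N$. For example, the cusps of the elliptic curve $X_1(14)$ are real, while its $2$-torsion generates $\mathbb Q(\sqrt{-7})$.

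### Method

A torsion class gives a root of a modular function. The unbounded denominators theorem [CDT] shows that the class is detected by its $q$-expansion. Hecke operators then show that the class comes from a modular unit once it has been depleted at the bad primes (§6). To undo the depletion we use the action of $SL_2(\mathbb Q_\ell)$ and Moore's theorem on its central extensions (§7).

Applying [CDT] to roots of modular functions is an idea of H. Yin, adapted to the Manin constant in [CLN]. Section 4 builds on Kubert's universal distribution [KL] and on Anderson's method of computing its sign cohomology by a resolution. Sections 6 and 7 are modelled on Kirillov models and Ihara's lemma.

## 2. Notation and quoted results

Put $e(x)=e^{2\pi ix}$, $q^\nu=e(\nu\tau)$ and $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Put
$$G=GL_2(\mathbb A),\quad G_\ell=SL_2(\mathbb Q_\ell),\quad K_\ell=SL_2(\mathbb Z_\ell),\quad P_\ell=n(\mathbb Q_\ell),\quad \iota=-1\in G.$$
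Groups act on the right, modules are smooth, and cohomology is continuous. A superscript $+$ denotes $\iota$-invariants. We fix a prime $p$, possibly $2$, and put $D=\mathbb Q_p/\mathbb Z_p$. For a set $\Sigma$ of primes, a *$\Sigma$-number* is a positive integer whose prime factors lie in $\Sigma$.

We use four standard facts.

* **(G1)** $G_\ell$ is perfect. So it acts trivially on any extension of trivial modules.
* **(G2)** Proper open subgroups of $G_\ell$ are compact. So a vector fixed by $P_\ell$, or by both $K_\ell$ and $n(1/\ell)\in P_\ell$, is fixed by $G_\ell$.
* **(G3)** For $\ell\ne p$ and $i=1,2$, the group $H_i(SL_2(\mathbb Z/\ell^k),\mathbb Z)$ has order prime to $p$. Indeed, the abelianization is an $\ell$-group, and the Sylow $p$-subgroups are cyclic or generalized quaternion.
* **(G4)** The closure of $\Gamma_1(N)$ in $K_\ell$ is topologically generated by the unipotent stabilizers of the cusps $\infty$ and $0$. The same holds for $\Gamma(N)$ with the cusps $\infty,0,1$. For $\ell\mid N$ this follows from the Iwahori factorization.

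Let $\mathcal F_N$ be the field of functions of level $N$ with coefficients in $\mathbb Q(\zeta_N)$. We always take $N\ge3$. By [Sh, Ch. 6], $G$ acts on $\mathcal F$ and $\mathcal R$. Here $GL_2^+(\mathbb Q)$ acts by substitution, and $\operatorname{diag}(1,d)$, for $d\in\hat{\mathbb Z}^\times$, acts on coefficients by $\zeta\mapsto\zeta^d$. Elements of $\mathcal R$ have bounded denominators.

We quote the following theorems.

* **(UD)** [CDT, main theorem] *Let $g$ be holomorphic on $\mathfrak H$ and have a power in $\mathcal R$. If its $q$-expansion has cyclotomic coefficients with bounded denominators, then $g\in\mathcal R$.*

  The theorem is stated there for forms on finite-index subgroups with coefficients in $\mathbb Z$. The Galois conjugates of $g$ are again holomorphic roots of elements of $\mathcal R$. So it applies to the traces $\operatorname{Tr}(\alpha g)$, multiplied by an integer and a power of the discriminant. This gives the form above.

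* **(Inv)** [CDT, §4.5] *The group $\varinjlim_N\operatorname{Hom}(\Gamma(N),\mathbb F_p)$ has no nonzero $SL_2(\hat{\mathbb Z})$-invariants.*

* **(Mo)** [Mo] *For a countable trivial module $A$, we have $H^2(G_\ell,A)=\operatorname{Hom}(\mu(\mathbb Q_\ell),A)$.*

* **(KL)** [KL, Ch. 2] *For nonzero $a\in(\mathbb Q/\mathbb Z)^2$, the Siegel unit*
$$g_a=q^{B_2(\{a_1\})/2}\prod_{\pm}\ \prod_{x>0,\ x\equiv\pm a_1\ (\mathbb Z)}\bigl(1-e(\pm a_2)q^x\bigr)$$
*lies in $\mathcal R^\times$. Up to constants, $g_ak=g_{ak}$ for $k\in GL_2(\hat{\mathbb Z})$. Every element of $U:=\mathcal R^\times/(\mathbb Q^{\rm ab})^\times$ has a positive power in the group generated by the $g_a$.*

## 3. Kummer classes and their expansions

Let $V\subset(\mathcal F^\times/(\mathbb Q^{\rm ab})^\times)\otimes D$ consist of the elements $f\otimes p^{-n}$ such that the divisor of $f$ on $\mathfrak H$ is divisible by $p^n$. Let $V_N$ be the subgroup of those for which $f$ can be taken in $\mathcal F_N$. Taking the class of $p^{-n}\operatorname{div}f$ gives an exact sequence of $G$-modules
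$$0\to U\otimes D\to V\to W\to0,\qquad W=(\operatorname{Pic}\mathcal R)[p^\infty].$$

For a prime $r\nmid Np$, the Hecke operator on $V_N$ is induced by
$$T_rf=(f\alpha_r)(r\tau)\prod_{b=0}^{r-1}f\Bigl(\frac{\tau+Nb}{r}\Bigr),$$
where $\alpha_r\in SL_2(\mathbb Z/N)$ is the diagonal matrix giving the diamond operator.

**Lemma 3.1.**

1. *$V^{SL_2(\hat{\mathbb Z})}=0$.*
2. *For $\ell\ne p$, the group $V^{K_\ell}$ is fixed by $GL_2(\mathbb Z_\ell)$.*
3. *A subgroup of $V_N$ stable under the diagonal matrices of $GL_2(\mathbb Z/N)$ is stable under $T_r$ for all $r\nmid Np$.*

*Proof.* Send $f\otimes p^{-n}$ to the character by which $\Gamma(N)$ acts on $f^{1/p^n}$. A normalized root has cyclotomic coefficients, so this embeds $V$ in
$$\varinjlim\operatorname{Hom}(\Gamma(N),\mu_{p^\infty})=\varinjlim H^1(Y(N)_{\bar{\mathbb Q}},\mu_{p^\infty}).$$
Thus (1) follows from (Inv).

Give $Y(N)$ the model over $\mathbb Q$ defined by functions with rational coefficients. After the substitution $\tau\mapsto N\tau$, this is a quotient of $Y_1(N^2)$ by diamond operators. The embedding is Galois equivariant, where $\sigma$ acts on $V$ as $\operatorname{diag}(1,\chi_{\rm cyc}(\sigma))$. The Eichler–Shimura relation expresses $T_r$ on $H^1$ in terms of $\operatorname{Frob}_r^{\pm1}$ and diamond operators. This gives (3).

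An element of $V^{K_\ell}$ is represented by a $K_\ell$-invariant character of some $\Gamma(N\ell^k)$ with $\ell\nmid N$. By (G3) this character extends to $\Gamma(N)$. By good reduction it is fixed by inertia at $\ell$, whose image under $\chi_{\rm cyc}$ is $\mathbb Z_\ell^\times$. This gives (2). ∎

Put $\mathcal O_N=\mathbb Z[\zeta_N]\otimes\mathbb Z_p$, and define the multiplicative groups
$$\Lambda_N=1+q^{1/N}\mathcal O_N[[q^{1/N}]],\qquad\Lambda=\bigcup_N\Lambda_N.$$
These are torsion-free $\mathbb Z_p$-modules, and $\Lambda_N$ is saturated in $\Lambda$. For $b\in\mathbb A$, let $n(b)$ act by $q^\nu\mapsto e(\nu b)q^\nu$, using $\mathbb A/\hat{\mathbb Z}=\mathbb Q/\mathbb Z$.

Let $0\neq f\in\mathcal R\cap\mathcal F_N$ and $t=q^{1/N}$. At each finite place $\lambda$ of $\mathbb Q(\zeta_N)$, Weierstrass preparation gives a unique factorization
$$f=c\,t^m\,\Phi_\lambda(t)\,\rho_\lambda(t).$$
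Here $c$ is a constant, $\rho_\lambda\in1+t\mathcal O_\lambda[[t]]$, and $\Phi_\lambda$ is a polynomial with constant term $1$ whose roots lie in the open unit disc. Put $\kappa(f)=(\rho_\lambda)_{\lambda\mid p}\in\Lambda_N$.

This extends to a homomorphism $\kappa:\mathcal F^\times\to\Lambda$. It commutes with the Galois action on coefficients and with the substitutions $\tau\mapsto a\tau+b$ for $a\in\mathbb Q_{>0}$, $b\in\mathbb Q$. By smoothness it commutes with each $P_\ell$.

**Lemma 3.2.** *The map $\kappa:V\to\Lambda\otimes D$ is injective, and $V^{G_\ell}=0$ for every $\ell$.*

*Proof.* Suppose that $f\otimes p^{-1}\in V$ and that $\kappa(f)$ is a $p$-th power. We may assume that $f\in\mathcal R\cap\mathcal F_N$ and $c=1$. The ideal $(f)$ is a $p$-th power in $\mathcal R\cap\mathcal F_N$. It is therefore a $p$-th power in the principal ideal domain $\mathcal O_\lambda[[t]][t^{-1}]\otimes\mathbb Q$. So every $\Phi_\lambda$ is the $p$-th power of a polynomial, and almost all of them equal $1$.

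The series $\rho_\lambda^{1/p}$ is integral. This is automatic for $\lambda\nmid p$ and is the hypothesis for $\lambda\mid p$. Hence $f^{1/p}$ has bounded denominators, and it lies in $\mathcal R$ by (UD). This proves injectivity.

It remains to show that $(\Lambda/\Lambda^p)^{P_\ell}=0$. A nontrivial class has a representative $F=1+ct^m+\cdots\in\Lambda_N$ with $c\notin p\mathcal O_N$. For any root of unity $\zeta$ of $\ell$-power order there is $n\in P_\ell$ with
$$Fn/F=1+c(\zeta-1)t^m+\cdots.$$
If $\zeta\notin\mathbb Q(\zeta_N)$, then $p$ does not divide $c(\zeta-1)$. So $Fn/F$ is not a $p$-th power. ∎

We need Fourier coefficients on $\Lambda$. Let $m$ be a positive rational number with $\operatorname{ord}_pm=0$. If $\log F=\sum b_\nu q^\nu$, put
$$a_m(F)=\exp\sum_{i\in\mathbb Z}b_{mp^i}\,q^{p^i}.$$
Let $E(X)=\exp\sum_{i\ge0}X^{p^i}/p^i$ be the Artin–Hasse series. By successive approximation, each $F\in\Lambda_N$ is a convergent product of factors $E(\zeta q^\nu)^c$ with $\zeta\in\mu_N$ and $c\in\mathbb Z_p$. The series $a_m(F)(q^m)$ collects the factors with $\nu\in mp^{\mathbb Z}$.

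Hence $a_m$ is an endomorphism of $\Lambda$, and an element of $\Lambda\otimes D$ is zero if all its $a_m$ are zero. For $v\in V$ we write $a_m(v)$ for $a_m(\kappa v)$. In additive notation, for $v\in V_N$ and integral $m$,
$$a_m(T_rv)=r\,a_{mr}(v)+a_{m/r}(v\alpha_r).\tag{3.1}$$
The last term is zero unless $r\mid m$.

## 4. The universal distribution

Let $\mathcal S=\bigotimes'_\ell\mathcal S_\ell$ be the group of locally constant, compactly supported functions $\mathbb A^2\to\mathbb Z$. We use row vectors, and $(\phi g)(x)=\phi(xg^{-1})$. Let $Q=\mathbb Q_{>0}\subset G$ be the group of positive rational scalars. Let $Q_\Sigma$ be its subgroup generated by a set of primes $\Sigma$. Define $G$-modules
$$\mathcal H=\mathcal S_Q\ \ (\text{coinvariants}),\qquad M=\mathcal H\otimes D.$$
Let $\epsilon:\mathcal H\to\mathbb Z$ be evaluation at $0$. Let $\eta\in\mathcal H$ be the class of $1_{\hat{\mathbb Z}^2}$.

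Let $X_\ell$ be the set of primitive vectors in $\mathbb Z_\ell^2$. Let $I_\ell$ be the group of locally constant functions $X_\ell\to\mathbb Z$ modulo constants. For squarefree $d$, put $I_d=\bigotimes_{\ell\mid d}I_\ell$. These are free abelian groups.

Call a closed subgroup $L=\prod L_\ell$ of $GL_2(\hat{\mathbb Z})$ *good* if each $L_\ell$ is topologically generated by elements having a fixed point on $X_\ell$. Trivial factors are allowed. By (G4), the closures of $\Gamma(N)$ and $\Gamma_1(N)$ are good.

**Lemma 4.1.** *Let $L$ be good.*

1. *$\mathcal S^L$ is free over $\mathbb Z[Q]$.*
2. *For every abelian group $A$, we have $(\mathcal H\otimes A)^L=(\mathcal S^L)_Q\otimes A$.*
3. *$\mathcal H^L$ has an exhaustive increasing filtration, indexed by squarefree $d$, with graded pieces $I_d^L$. It is equivariant for the normalizer of $L$ in $GL_2(\hat{\mathbb Z})$.*

*Proof.* Let $\mathcal S_\ell^0\subset\mathcal S_\ell$ be the subgroup with basis $1_{\ell^k\mathbb Z_\ell^2}$, $k\in\mathbb Z$. Restriction to the shells $\ell^kX_\ell$ gives
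$$\mathcal S_\ell^{L_\ell}/\mathcal S_\ell^0=\bigoplus_{k\in\mathbb Z}I'_\ell,$$
where $I'_\ell$ is the free abelian group of $L_\ell$-invariant functions on $X_\ell$ modulo constants.

Filter $\mathcal S^L$ by the sums, over squarefree $d'\le d$, of the subgroups
$$\bigotimes_{\ell\mid d'}\mathcal S_\ell^{L_\ell}\otimes{\bigotimes_{\ell\nmid d'}}'\mathcal S^0_\ell.$$
The $d$-th graded piece is a direct sum of copies of $I'_d=\bigotimes_{\ell\mid d}I'_\ell$, which $Q$ permutes simply transitively. This proves (1). It also filters $(\mathcal S^L)_Q$ with graded pieces $I'_d$. For $L=1$ it filters $\mathcal H$ with graded pieces $I_d$.

Suppose that $\phi:X_\ell\to A$ is $L_\ell$-invariant modulo constants. Then $k\mapsto\phi k-\phi$ is a homomorphism $L_\ell\to A$. It vanishes on elements having a fixed point, so it is zero. Thus $(I_\ell\otimes A)^{L_\ell}=I'_\ell\otimes A$. Applying this one prime at a time gives $(I_d\otimes A)^L=I'_d\otimes A$. Now (2) and (3) follow by induction along the filtration. ∎

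In particular, $\mathcal H$ is a free abelian group and $M^{K_\ell}=M^{GL_2(\mathbb Z_\ell)}$. The proof of (1) also applies to a tensor product over any set of primes $\Sigma$, with $Q_\Sigma$ in place of $Q$.

**Lemma 4.2.** *Let $\Sigma$ be a finite set of primes not containing $p$. Then $H^1(\prod_{\ell\in\Sigma}K_\ell,\,I_d\otimes D)=0$ for all $d$. In particular, $H^1(K_\ell,M)=0$ for $\ell\ne p$.*

*Proof.* If no $\ell\in\Sigma$ divides $d$, the action is trivial and (G3) applies.

Otherwise choose such an $\ell$. As a $K_\ell$-module, $I_d\otimes D$ is a sum of copies of $(\operatorname{Ind}_{n(\mathbb Z_\ell)}^{K_\ell}D)/D$. We have $H^1(n(\mathbb Z_\ell),D)=0$, and $H^1(K_\ell,D)=H^2(K_\ell,D)=0$ by (G3). So both $H^0$ and $H^1$ of $K_\ell$ vanish on $I_d\otimes D$. Now apply inflation–restriction. ∎

**Lemma 4.3.** *Let $\Sigma$ be a set of primes, and let $L_\ell=K_\ell$ for $\ell\notin\Sigma$. For $\ell\in\Sigma$, let $L_\ell$ be trivial or, if $\ell$ is odd, a proper principal congruence subgroup of $K_\ell$. Then*
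$$\hat H^i(\langle\iota\rangle,\mathcal H^L)\cong\bigoplus_{j\equiv i\ (2)}\Bigl(\bigwedge\nolimits^jQ_\Sigma\Bigr)\otimes\mathbb F_2.$$
*For $r\in\Sigma$, the normalizer of $L_r$ in $G_r$ acts trivially on this group. The natural map to $\hat H^i(\langle\iota\rangle,\mathcal H)$ is injective.*

*Proof.* First let $\Sigma$ be finite, and put $\mathcal S'=\bigotimes_{\ell\in\Sigma}\mathcal S_\ell^{L_\ell}$. It is free over $\mathbb Z[Q_\Sigma]$, with coinvariants $\mathcal H^L$. So the Koszul complex $\mathcal S'\otimes\bigwedge^\bullet Q_\Sigma$ resolves $\mathcal H^L$.

Evaluation at $0$ maps this complex onto $\bigwedge^\bullet Q_\Sigma$, which has zero differential and trivial action. The terms of the kernel are induced $\langle\iota\rangle$-modules, because $\iota$ acts freely on the $L$-orbits of nonzero vectors in $\prod_{\ell\in\Sigma}\mathbb Q_\ell^2$. So evaluation induces an isomorphism on Tate hypercohomology, which gives the formula.

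Evaluation at $0$ is invariant under the normalizer. It is also compatible with enlarging $\Sigma$ and shrinking $L$. The case of infinite $\Sigma$ and the injectivity follow by passing to the limit. ∎

We will use this together with the identity $\hat H^i(\langle\iota\rangle,M^L)=\hat H^{i+1}(\langle\iota\rangle,\mathcal H^L)\otimes\mathbb Z_p$.

**Lemma 4.4.** *For every prime $\ell$, including $\ell=p$, we have $M^{G_\ell}=0$. Moreover $H^1(G_\ell,M[p^n])$ is killed by $|\mu(\mathbb Q_\ell)|$.*

*Proof.* Let $Q'\subset Q$ be generated by the primes other than $\ell$, and put $\mathcal M=(\mathcal S/p^n)_{Q'}$. Freeness over $\mathbb Z[Q]$ gives an exact sequence
$$0\to\mathcal M\xrightarrow{[\ell]-1}\mathcal M\to M[p^n]\to0.$$
The module $\bigotimes'_{r\ne\ell}\mathcal S_r$ is free over $\mathbb Z[Q']$. So, as a $G_\ell$-module, $\mathcal M\cong\mathcal S_\ell\otimes A$ for a countable trivial module $A$ killed by $p^n$. By (Mo), it suffices to prove
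$$H^0(G_\ell,\mathcal M)=H^1(G_\ell,\mathcal M)=0,\qquad H^2(G_\ell,\mathcal M)\hookrightarrow H^2(G_\ell,A).\tag{4.1}$$

Let $\mathcal M^0$ be the kernel of evaluation at zero, $\mathcal M\to A$. Since $\mathbb Q_\ell^2\smallsetminus0=P_\ell\backslash G_\ell$, we have
$$\mathcal M^0=\operatorname{Ind}_B^{G_\ell}A[\mathbb Z],\qquad B=P_\ell\rtimes\operatorname{diag}(\ell,\ell^{-1})^{\mathbb Z}.$$
The subgroup $B$ is closed and cocompact.

The group $P_\ell$ has no higher cohomology on trivial modules killed by $p^n$. Indeed, it is the union of the groups $\ell^{-k}\mathbb Z_\ell$, and restriction in positive degree is zero after $n$ steps. By Shapiro's lemma [CW],
$$H^i(G_\ell,\mathcal M^0)=H^i(\mathbb Z,A[\mathbb Z]).$$
This is $A$ for $i=1$ and zero otherwise.

The connecting map $A\to H^1(G_\ell,\mathcal M^0)=A$ is computed by restricting $a\cdot1_{\mathbb Z_\ell^2}$ to the orbit $\{(0,\ell^k)\}$. The result is the step function $a\cdot1_{k\ge0}$, whose coboundary represents $\pm a$. So the connecting map is bijective. Since $H^1(G_\ell,A)=0$, we obtain (4.1). ∎

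## 5. Modular units

For $\phi\in\mathcal S$, choose $m\in\mathbb Q_{>0}$ such that $\phi$ is invariant under translation by $(0,m)$. Put
$$h(\phi)=\prod_{x\in\mathbb Q_{>0}}\ \prod_{y\in\mathbb Q/m\mathbb Z}\Bigl(1-e\Bigl(\frac{x\tau+y}m\Bigr)\Bigr)^{\phi(x,y)}.$$
This is independent of $m$, because $\prod_{\zeta^k=1}(1-\zeta X)=1-X^k$. For a rational upper triangular matrix $\beta$ with positive diagonal, $h(\phi\beta)=h(\phi)\circ\beta$. So $h$ induces a homomorphism $\mathcal H\to\Lambda$ commuting with each $P_\ell$.

**Lemma 5.1.** *The map $h:\mathcal H/p\to\Lambda/\Lambda^p$ is injective.*

*Proof.* Suppose that $\phi$ represents a nonzero element of the kernel. Choose a finite set $\Sigma\ni p$ outside which $\phi$ has the factor $1_{\mathbb Z_\ell^2}$.

By Lemma 4.4 and (G2), we can apply an operator $n_\ell-1$ with $n_\ell\in P_\ell$, for each $\ell\in\Sigma$, and keep the class nonzero. Then $\phi(x,y)=0$ whenever $x_\ell=0$ for some $\ell\in\Sigma$. Cut $\phi$ into finitely many pieces and move them by $Q_\Sigma$. We may thus assume that $x_\ell\in\mathbb Z_\ell^\times$ on its support, for all $\ell\in\Sigma$.

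After rescaling $\tau$, we then have
$$h(\phi)=\prod_{x\ge1,\ (x,R)=1}F_x(q^x),\qquad F_x(q)=\prod_{\zeta\in\mu_R}(1-\zeta q)^{c(x,\zeta)}.$$
Here $R$ is a $\Sigma$-number divisible by every prime of $\Sigma$. The $c(x,\zeta)$ are the values of $\phi$, and they depend on $x$ only modulo $R$. We get a contradiction by showing that $p$ divides all of them.

Let $m$ be a $\Sigma$-number prime to $p$. For $k$ prime to $R$, the series $a_{mk}(F_x)^k$ is a Galois conjugate of $a_m(F_x)$. So $F_x$ is a $p$-th power as soon as these $a_m(F_x)$ are. For a prime $r\notin\Sigma$, we have
$$a_m(h(\phi))=a_m(F_1),\qquad a_{mr}(h(\phi))=a_{mr}(F_1)\,a_m(F_r).$$
Hence $F_1$ and all the $F_r$ are $p$-th powers. By Dirichlet's theorem, so is every $F_x$.

Consider the space of functions $c:\mu_R\to\mathbb F_p$ for which $\prod(1-\zeta q)^{c(\zeta)}$ is a $p$-th power. It is stable under translation by $\mu_{p^k}$, where $p^k\,\|\,R$. If it is nonzero, it contains a nonzero invariant function. The corresponding product has the form
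$$\prod_{\zeta\in\mu_{R/p^k}}(1-\zeta X)^{c'(\zeta)},\qquad X=q^{p^k},\quad c'\neq0,$$
and is the $p$-th power of an integral series in $X$. Reduce modulo a prime above $p$. The roots $\zeta$ stay distinct and the logarithmic derivative in $X$ vanishes, so $c'=0$. The space is therefore zero, as required. ∎

**Proposition 5.2.** *There is a $G$-isomorphism $U\cong\mathcal H^+\cap\ker\epsilon$ under which $\kappa$ corresponds to $h$. Hence $\mathcal H^+=U\oplus\mathbb Z\eta$ as a $GL_2(\hat{\mathbb Z})$-module.*

*Proof.* For a unit $u$, all the $\Phi_\lambda$ equal $1$. So $\kappa(u)$ is $u$ divided by its leading term. In particular $\kappa(u)$ does not depend on $p$, and $\kappa$ is injective on $U$. By Lemma 5.1, $h$ is injective on $\mathcal H$. Put $U'=\mathcal H^+\cap\ker\epsilon$, a saturated subgroup of $\mathcal H$.

After scaling, any $\phi$ with $\phi(0)=0$ is a combination of functions $1_{a+\hat{\mathbb Z}^2}$ with $a\in\mathbb Q^2\smallsetminus\mathbb Z^2$. So $h$ maps $(\ker\epsilon)(1+\iota)$ onto the group generated by the $\kappa(g_a)$.

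If $\xi\in U'$, then $2\xi=\xi(1+\iota)$. So some $q^\nu h(\xi)$ is a square root of a unit and has integral coefficients. By (UD) it is a unit. Thus $h(U')\subset\kappa(U)$. The quotient is torsion by (KL). It is torsion-free by Lemma 5.1, applied for every $p$. So the two groups are equal.

Equivariance may be checked on Siegel units. It holds for $GL_2(\hat{\mathbb Z})$ by (KL). It holds for rational upper triangular matrices with positive diagonal by substitution. These two groups generate $G$. ∎

From now on we regard $U\otimes D$ as a submodule of both $V$ and $M$. Since $M(1+\iota)=\mathcal H^+\otimes D$, the quotient $M^+/(U\otimes D)$ is an extension of $\hat H^0(\langle\iota\rangle,M)$ by the trivial module $D$. By Lemma 4.3, (G1) and smoothness,
$$SL_2(\mathbb A)\text{ acts trivially on }M^+/(U\otimes D).\tag{5.1}$$

## 6. Depleted classes come from units

**Proposition 6.1.** *Suppose that $p\mid N$, and let $\Sigma$ be the set of primes dividing $N$. For $v\in V_N$ and any elements $n_\ell\in P_\ell$,*
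$$w:=v\prod_{\ell\in\Sigma}(n_\ell-1)\in U\otimes D.$$

*Proof.* Put $V_\Sigma=\bigcup_kV_{N^k}$.

*Step 1: isolating the exponents.* For $\ell\in\Sigma\smallsetminus\{p\}$, let $\pi_{\ell,j}$ be the operator of averaging over the pro-$\ell$ group $n(\ell^{-j}\mathbb Z_\ell)$. It preserves $V_\Sigma$ and $U\otimes D$. It keeps $a_m$ if $\operatorname{ord}_\ell m\ge j$ and kills it otherwise.

We have $w\pi_{\ell,j}=0$ for $j\gg0$ and $w\pi_{\ell,j}=w$ for $j\ll0$. So $w$ is a finite sum of terms $w\prod_\ell(\pi_{\ell,j_\ell}-\pi_{\ell,j_\ell+1})$. Treat each term separately, and substitute $\tau\mapsto\tau/\prod\ell^{j_\ell}$. We are reduced to the case
$$w=w\pi,\qquad w=v'(n-1),\qquad\text{where }\ \pi=\prod_{\ell\in\Sigma\smallsetminus\{p\}}(\pi_{\ell,0}-\pi_{\ell,1}),$$
for some $v'\in V_\Sigma$ and $n\in P_p$. On $V_\Sigma\pi$, the coefficient $a_m$ vanishes unless $m$ is an integer prime to $N$.

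*Step 2: matching the first coefficient.* Let $z\in\hat{\mathbb Z}^\times\subset G$ be a scalar. Then $a_1(wz)=a_1(v'z)(n-1)$. The element $n$ fixes $q^{p^i}$ for all large $i$. Hence $a_1(wz)$ is a *finite* sum of terms $E(\zeta q^{p^i})\otimes c$, where $c\in D$ and the order of $\zeta$ is a $\Sigma$-number.

Since $\iota$ acts trivially on $V$, the function $z\mapsto a_1(wz)$ factors through $(\mathbb Z/R)^\times/\pm1$ for some power $R$ of $N$. Enlarge $R$ so that $\zeta^R=1$ for every $\zeta$ that occurs. For such a $\zeta=e(y)$, consider the unit $u=g_{(1/R,\,y)}(Rp^i\tau)$. We have
$$\kappa(uz)=\prod_\pm\ \prod_{k>0,\ k\equiv\pm z\ (R)}\bigl(1-\zeta^{\pm z}q^{kp^i}\bigr).$$
All these $k$ are prime to $p$, so only $k=1$ contributes to $a_1$. Thus $a_1(\kappa(uz))$ equals $E(\zeta q^{p^i})^{-1}$ if $z\equiv\pm1\pmod R$, and is trivial otherwise.

Combining scalar translates of such units, we find $u'\in(U\otimes D)\cap V_\Sigma$ with $a_1(u'z)=a_1(wz)$ for all $z$. Put $w'=w-u'\pi$. Then $w'=w'\pi$, and $a_1(w'z)=0$ for all $z$.

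*Step 3: the other coefficients.* Choose $k$ with $w'\in V_{N^k}$, and put
$$V^0=\{x\in V_{N^k}:a_1(xz)=0\text{ for all }z\in\hat{\mathbb Z}^\times\}.$$
This group is stable under scalars and under the Galois action, hence under all diagonal matrices. By Lemma 3.1(3) it is stable under $T_r$ for $r\nmid N$.

By (3.1) and induction on $m$, the coefficient $a_m$ vanishes on $V^0$ for every positive integer $m$ prime to $N$. So all coefficients of $w'$ vanish. By Lemma 3.2, $w'=0$. ∎

## 7. Proof of Theorem C

Form the pushout $\hat V=V\oplus_{U\otimes D}M$. It contains $V$ and $M$, and $\hat V/M=W$. Since $\iota$ acts trivially on $V$, we have
$$\hat V(\iota-1)\subset M,\qquad\hat V^+=V+M^+.$$
By (5.1),
$$\hat V^+(g-1)\subset V\qquad\text{for all }g\in SL_2(\mathbb A).\tag{7.1}$$
Put $Z=\hat V^{SL_2(\mathbb A)}$.

**Lemma 7.1.** *We have $\hat V^{G_\ell}=Z$ for every $\ell$. Moreover $Z\cap M=0$ and $2Z=0$.*

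*Proof.* Let $v$ be fixed by $G_\ell$. Then $v(\iota-1)\in M^{G_\ell}=0$, so $v\in\hat V^+$. If $g\in SL_2(\mathbb A)$ has trivial $\ell$-component, then (7.1) gives $v(g-1)\in V^{G_\ell}=0$. So $v\in Z$. Lemma 4.4 gives $Z\cap M=0$.

Finally, $2M^+\subset\mathcal H^+\otimes D$. So for $v\in Z$ we can write $2v=v_0+\eta\otimes c$ with $v_0\in V$. Then $v_0$ is fixed by $SL_2(\hat{\mathbb Z})$, so it is zero by Lemma 3.1(1). Hence $2v\in Z\cap M=0$. ∎

Put $\bar V=\hat V/Z$ and $\bar W=\bar V/M=W/Z$. By Lemma 7.1 and (G1), $\bar V^{G_\ell}=0$ for all $\ell$.

**Lemma 7.2.** *Let $K=GL_2(\mathbb Z_\ell)$, or let $\ell=2$ and $K=K_2$. If $v\in\bar V^K$ and its image in $\bar W$ is fixed by $G_\ell$, then $v\in M$.*

*Proof.* Let $\delta=\operatorname{diag}(\ell,\ell^{-1})\in G_\ell$. Then $v\delta-v$ lies in $M$. It is fixed by
$$K_0=K\cap\delta^{-1}K\delta=\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in K:\ell^2\mid c\right\}.$$
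This group is good. In the first case it is generated by unipotent matrices and the matrices $\operatorname{diag}(a,1)$ and $\operatorname{diag}(1,d)$. In the second case it is generated by the closure of $\Gamma_1(4)$ and the unipotent matrix $\left(\begin{smallmatrix}-1&1\\-4&3\end{smallmatrix}\right)$.

In both cases $K_0$ has three orbits on the vectors $(x,y)\in X_\ell$, given by $\operatorname{ord}_\ell x=0$, $\operatorname{ord}_\ell x=1$ and $\operatorname{ord}_\ell x\ge2$. So $\mathcal S_\ell^{K_0}$ is spanned by the characteristic functions of the lattices $\ell^k(\ell^i\mathbb Z_\ell\times\mathbb Z_\ell)$ with $i=0,1,2$. By Lemma 4.1(2),
$$v\delta-v=m_0+m_1+m_2,$$
where $m_0\in M^K$, and $m_1,m_2\in M$ are fixed by $n(1/\ell)\in P_\ell$.

The element $v+m_0=v\delta-m_1-m_2$ is therefore fixed by both $K$ and $n(1/\ell)$. By (G2) it lies in $\bar V^{G_\ell}=0$. ∎

**Lemma 7.3.** *For $\ell\ne p$, we have $\bar W^{G_\ell}=0$.*

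*Proof.* By (G1), a fixed element of $\bar W$ lifts to $W^{G_\ell}$. By Lemma 4.2 it lifts further to some $v\in\hat V^{K_\ell}$. By Lemma 7.2, it suffices to show that $v(k-1)\in Z$ for all $k\in GL_2(\mathbb Z_\ell)$.

Choose a prime $r\ne\ell$, and let $g_1,g_2\in G_r$. The element $v(\iota-1)$ defines a class in $H^1(\langle\iota\rangle,M^{K_\ell})$. By Lemma 4.3, $G_r$ acts trivially on this group. So there is $m\in M^{K_\ell}$ with
$$v(g_1-1)-m\in\hat V^+.$$
By (7.1), $\bigl(v(g_1-1)-m\bigr)(g_2-1)$ lies in $V^{K_\ell}$. It is thus fixed by $k$, by Lemma 3.1(2). The element $m$ is also fixed by $k$. Hence
$$v(k-1)(g_1-1)(g_2-1)=0\qquad\text{for all }g_1,g_2\in G_r.$$
By (G1), $v(k-1)\in\hat V^{G_r}=Z$. ∎

*Proof of Theorem C.* Let $w\in\bar W$. By Proposition 6.1 there is a finite set $\Sigma\ni p$ such that
$$w\prod_{\ell\in\Sigma}(n_\ell-1)=0\qquad\text{for all choices of }n_\ell\in P_\ell.$$
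By Lemma 7.3 and (G2), $\bar W^{P_\ell}=0$ for $\ell\ne p$. So we can remove the factors with $\ell\ne p$ one at a time. It follows that $P_p$, and hence $G_p$, acts trivially on $\bar W$.

Lift $w$ to $v\in\bar V$, and suppose that $p^n$ kills $v$. Then $g\mapsto v(g-1)$ is a cocycle $G_p\to M[p^n]$. By Lemma 4.4,
$$|\mu(\mathbb Q_p)|\,v\in M+\bar V^{G_p}=M.$$
If $p$ is odd, this gives $\bar W=0$. Also $Z=0$, so $W=0$. If $p=2$, we get $2\bar W=0$. Since $2Z=0$, this gives $4W=0$.

Finally, let $p=2$ and let $N$ be odd. A $2$-primary class in $\operatorname{Pic}Y_{\Gamma(N)}$ comes from some $f\otimes2^{-n}$ with $f\in\mathcal F_N\mathbb Q^{\rm ab}$. This element is fixed by $K_2$. By Lemma 7.2, its image in $\bar W$ is zero. So its image in $W$ lies in $Z$, and is fixed by $SL_2(\mathbb A)$. ∎

## 8. Proof of Theorem A

For $N\le4$ the curves have genus zero, and Theorems A and B are trivial. So let $N\ge5$. Let $L$ be the closure of $\Gamma$ in $SL_2(\hat{\mathbb Z})$. The cusps are rational over $\mathbb Q^{\rm ab}$ and $C_\Gamma$ is finite, so
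$$(\operatorname{Pic}Y_\Gamma)_{\rm tors}=J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}/C_\Gamma.$$

**Proposition 8.1.** *The kernel of $\operatorname{Pic}Y_\Gamma\to\operatorname{Pic}\mathcal R$ is killed by $8$. It is zero if $\Gamma=\Gamma(N)$ with $N$ odd.*

*Proof.* The map $\operatorname{Spec}\mathcal R\to Y_\Gamma$ is a pro-étale Galois cover with group $L$. So the kernel is $H^1(L,\mathcal R^\times)$. There is an exact sequence
$$U^L\to\operatorname{Hom}(L,\mathbb Q/\mathbb Z)\to H^1(L,\mathcal R^\times)\to H^1(L,U).$$

*The last term.* Lemma 4.1(2), with $A=\mathbb Q/\mathbb Z$, gives $H^1(L,\mathcal H)=0$. Now use Proposition 5.2 and the sequence $0\to\mathcal H^+\to\mathcal H\to\mathcal H(\iota-1)\to0$. We get
$$H^1(L,U)=H^1(L,\mathcal H^+)=\ker\bigl(H^1(\langle\iota\rangle,\mathcal H^L)\to H^1(\langle\iota\rangle,\mathcal H)\bigr).$$
This group is killed by $2$. For $\Gamma(N)$ with $N$ odd, it is zero by Lemma 4.3.

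*The first map.* We show that its cokernel is killed by $4$, and is zero for odd $N$.

A character of $L$ is determined by its values on the two or three unipotent generators in (G4). Conjugation by a torus normalizing a generator shows that its value is killed by $a^2-1$, for all $a\in\hat{\mathbb Z}^\times$ with $a\equiv1\pmod N$. So every character is killed by $\operatorname{lcm}(24,2N)$.

For the character of $u\in U^L$, these values are the orders of $u$ at the corresponding cusps, modulo $\mathbb Z$. Put $\theta=(1-N)/(2N)$ and
$$\beta(a)=\tfrac N2B_2(\{a/N\})\equiv\tfrac N{12}+a^2\theta\pmod{\mathbb Z}.$$

For $\Gamma(N)$, the unit $g_{(a/N,b/N)}$ has orders $\beta(a),\beta(b),\beta(a+b)$ at $\infty,0,1$. Consider $g_{2x}^3\,g_{3x}^{-1}\,g_x^{-2}$ with $Nx=(1,0)$, $(0,1)$ and $(1,-1)$. These units give the value vectors
$$(\theta,0,\theta),\qquad(0,\theta,\theta),\qquad(\theta,\theta,0).$$
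For $\Gamma_1(N)$, the same unit with $Nx=(0,1)$ gives $(0,\theta)$, and its Fricke transform gives $(\theta,0)$. Since $2\theta\equiv1/N$, in both cases every character killed by $N$ comes from $U^L$.

Suppose that $p\in\{2,3\}$ does not divide $N$. Then the $p$-primary characters factor through $K_p$. They form a cyclic group of order dividing $12$, since $SL_2(\mathbb Z)^{\rm ab}=\mathbb Z/12$. The unit $g_{(0,1/N)}$ has order $N/12$ or $1/12$ at $\infty$, so the $p$-part of its character generates this group.

Only the $2$-primary characters $\chi$ for even $N$ remain. For these, $4\chi$ is killed by $N$. ∎

Theorem C and Proposition 8.1 give $32\cdot J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}\subset C_\Gamma$.

For the second assertion of Theorem A, let $n$ be odd. Let $F$ be a Galois CM field containing $\mu_{Nn}$, and put $A=J_\Gamma(F)[n]$. We use the model over $\mathbb Q$ defined by rational $q$-expansions. Its Hecke and diamond operators commute with the Galois action.

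By the Eichler–Shimura relation and the Chebotarev theorem, for each $\sigma\in\operatorname{Gal}(F/\mathbb Q)$ the operator
$$\sigma+d(\sigma)\sigma^{-1}$$
on $A$ commutes with the Galois action. Here $d$ is the product of the cyclotomic character and a character with values in the diamond operators.

Complex conjugation $c$ is central in $\operatorname{Gal}(F/\mathbb Q)$, and $d(c)=-1$. Replacing $\sigma$ by $c\sigma$ shows that $\sigma-d(\sigma)\sigma^{-1}$ also commutes with the Galois action. Hence so does $2\sigma$. Since $n$ is odd, the action on $A$ is abelian. So $A\subset J_\Gamma(\mathbb Q^{\rm ab})$, and therefore $A\subset C_\Gamma$. This proves Theorem A. ∎

## 9. Proof of Theorem B

Let $N\ge5$ be odd and take $p=2$. Put $\Delta=SL_2(\mathbb Z/N)$ and $Y=Y(N)_{\bar{\mathbb Q}}$. We first treat $\Gamma=\Gamma(N)$, with closure $L$.

*In this section, all cohomology groups of finite groups are localized at $2$.* By (G3) and the Künneth formula,
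$$H^1(\Delta,A)=H^2(\Delta,A)=0\qquad\text{for every trivial module }A.\tag{9.1}$$

**Step 1. We have $J_\Gamma(\mathbb Q^{\rm ab})_{\rm tors}/C_\Gamma=(\operatorname{Pic}Y)^\Delta[2^\infty]$.**

The inclusion $\subset$ follows from Theorem C and Proposition 8.1.

Conversely, let $x\in J_\Gamma(\bar{\mathbb Q})$ have $2$-power order and be $\Delta$-invariant modulo $C_\Gamma$. For $\sigma\in\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q^{\rm ab})$, the point $\sigma x-x$ is $\Delta$-invariant. It corresponds to a $\Delta$-invariant character $\Gamma(N)\to D$ that is trivial on $n(N)$. By (9.1), this character extends to $SL_2(\mathbb Z)$. The extension is trivial on $n(1)$ because $N$ is odd, so it is trivial. Hence $\sigma x=x$.

**Step 2. Reduction to the cohomology of units.**

Let $\mathscr M$ be the moduli stack of elliptic curves over $\bar{\mathbb Q}$. The $\Delta$-torsor $Y\to\mathscr M$ gives a sequence, exact after localizing at $2$,
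$$\operatorname{Pic}\mathscr M\to(\operatorname{Pic}Y)^\Delta\to H^2(\Delta,\mathcal O(Y)^\times)\to H^2(\mathscr M,\mathbb G_m).$$
The last group is torsion-free, by the Kummer sequence and the vanishing of $H^2(SL_2(\mathbb Z),\mathbb Q/\mathbb Z)$. The first is $\mathbb Z/12$, generated by the Hodge bundle $\omega$. The bundle $\omega^3$ is trivial on $Y$, since the value of $\wp'$ at a point of order $N$ never vanishes.

Put $U_N=\mathcal O(Y)^\times/\bar{\mathbb Q}^\times$. Using (9.1), we obtain
$$(\operatorname{Pic}Y)^\Delta[2^\infty]\cong\ker\bigl(\partial:H^2(\Delta,U_N)\to H^3(\Delta,\bar{\mathbb Q}^\times)\bigr).$$

**Step 3. We have $H^2(\Delta,U_N)\cong(\mathbb Z/2)^{2^{s-1}}$.**

Write $\mathcal H_N=\mathcal H^L$ and $M_N=M^L=\mathcal H_N\otimes D$. The quotient $U^L/U_N$ embeds in the character group of $L$. Its $2$-part consists of characters of $K_2$, so $\Delta$ acts trivially on it. Also $\mathcal H_N^+=U^L\oplus\mathbb Z\eta$. By (9.1),
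$$H^2(\Delta,U_N)=H^2(\Delta,\mathcal H_N^+)=H^1(\Delta,\mathcal H_N^+\otimes D).$$

By Lemma 4.1, the invariants of $\prod_{\ell\nmid N}K_\ell$ in $M$ are filtered by the modules $I_d\otimes D$ with $d\mid N$. Lemma 4.2 and inflation therefore give $H^1(\Delta,M_N)=0$.

Next, $M_N^\Delta=\eta\otimes D$. The map $\epsilon$ is injective on this group and vanishes on $M_N(\iota-1)$. So $M_N(\iota-1)$ has no $\Delta$-invariants, and hence $H^1(\Delta,M_N^+)=0$. Now consider
$$0\to\mathcal H_N^+\otimes D\to M_N^+\to\hat H^0(\langle\iota\rangle,M_N)\to0.$$
The first two terms have the same invariants, namely $\eta\otimes D$. By Lemma 4.3, $\Delta$ acts trivially on the third, and
$$H^1(\Delta,\mathcal H_N^+\otimes D)\cong\hat H^0(\langle\iota\rangle,M_N)\cong\bigoplus_{j\text{ odd}}\bigwedge\nolimits^j\mathbb F_2^{\,s}.$$
This space has dimension $2^{s-1}$.

**Step 4. The map $\partial$ has rank $s$.**

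Put $\Delta_\ell=SL_2(\mathbb F_\ell)$. By (G3) and the Künneth formula, inflation gives
$$H^3(\Delta,\bar{\mathbb Q}^\times)=\bigoplus_{\ell\mid N}H^3(\Delta_\ell,\bar{\mathbb Q}^\times).$$
The Sylow $2$-subgroups of $\Delta_\ell$ are generalized quaternion, so $\Delta_\ell$ has $2$-period $4$ [Sw]. Hence $H^3(\Delta_\ell,\bar{\mathbb Q}^\times)=H^4(\Delta_\ell,\mathbb Z)$ is cyclic, of order the $2$-part of $|\Delta_\ell|$. A generator $c_\ell$ restricts to a generator on every subgroup.

By Step 3 the image of $\partial$ is killed by $2$, so its rank is at most $s$. By functoriality in the level, it remains to show that $\partial\ne0$ at each odd prime level $\ell$.

Let $\tilde\Pi$ be the multiplicative abelian group generated by $\bar{\mathbb Q}^\times$ and symbols $k_a$, for $0\ne a\in\mathbb F_\ell^2$, subject to $k_{-a}=(-1)\cdot k_a$. It is an extension of the permutation module $\Pi=\mathbb Z[H\backslash\Delta_\ell]$ by $\bar{\mathbb Q}^\times$, where $H=\pm n(\mathbb F_\ell)$ is cyclic of order $2\ell$. The rule
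$$k_a\mapsto\wp'\bigl((a_1\tau+a_2)/\ell;\ \mathbb Z\tau+\mathbb Z\bigr)$$
maps the degree-zero part of $\tilde\Pi$ equivariantly to the units of $Y(\ell)_{\bar{\mathbb Q}}$.

By (9.1), every class in $H^2(\Delta_\ell,\Pi)$ comes from the degree-zero part of $\Pi$. So it suffices to show that the connecting map
$$H^2(H,\mathbb Z)=H^2(\Delta_\ell,\Pi)\to H^3(\Delta_\ell,\bar{\mathbb Q}^\times)$$
is nonzero. By Shapiro's lemma, this map is cup product with the sign character of $H$, followed by corestriction.

By periodicity for the cyclic group $H$, the cup product of the sign character with a generator is the element of order $2$ in $H^3(H,\bar{\mathbb Q}^\times)$. This element is the restriction of $c_\ell$. Its corestriction is $[\Delta_\ell:H]\,c_\ell$, which is nonzero because $|H|$ is even.

**Conclusion.** Steps 1–4 show that, for $\Gamma(N)$, the quotient is $(\mathbb Z/2)^{2^{s-1}-s}$, with trivial action of $\Delta$.

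The cover $Y_{\Gamma(N)}\to Y_{\Gamma_1(N)}$ is étale and Galois of odd degree $N$. So $(\operatorname{Pic}Y_{\Gamma_1(N)})[2^\infty]$ is the group of invariants of the covering group in $(\operatorname{Pic}Y_{\Gamma(N)})[2^\infty]$, which is the whole group. The odd part vanishes by Theorem A. This proves Theorem B for $\Gamma_1(N)$ as well. ∎
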